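\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\HG}{\mathbb{H}_\Gamma}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\oo}{\otimes}
\newcommand{\eps}{\varepsilon}
\newcommand{\us}{\underline{s}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fib}{\mathrm{Fib}}
\newcommand{\Res}{\operatorname{Res}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{maintheorem}[equation]{Main Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
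\newtheorem{subremark}{Remark}[equation]

\begin{document}
\title{The level of a quaternion algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a positive integer is the level of a quaternion division
algebra if and only if, in its binary expansion, every pair of adjacent
ones is followed only by zeros. The same holds for sublevels.
The examples come from Real bundles of Clifford algebras, and their
levels are computed using equivariant Stiefel--Whitney classes.
\end{abstract}
\maketitle

In this paper we find all the possible levels of quaternion division
algebras, by passing from an algebra to a Real vector bundle of algebras
on a space with involution. The {\it level} $s(D)$ of a ring $D$ is the
least $n$ such that $-1$ is a sum of $n$ squares in $D$. The
{\it sublevel} $\us(D)$ of a division ring is the least $n$ such that
$0$ is a sum of $n+1$ nonzero squares.

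Pfister proved that the level of a field is a power of~2 if it is finite
\cite{Pfister}, while Dai, Lam and Peng used the Borsuk--Ulam theorem
to show that commutative rings have all possible levels \cite{DLP}.
The corresponding problem for quaternion division algebras goes back to
Lewis \cite{Lewis87,Lewis89} and Leep \cite{Leep}.
Lewis realized the levels $2^k$ and $2^k+1$ and the sublevels $2^k$;
Kr\"uskemper and Wadsworth realized the sublevel~3 \cite{KrW}.
Hoffmann showed that infinitely many other levels occur, by trapping
them in intervals \cite{Hoffmann08}. O'Shea extended this method, and
conjectured that certain quaternion algebras have level and sublevel
$n$, for every $n$ \cite{OShea}. We know of no earlier result
which excludes any value. It turns out that almost all values are excluded.

We say that an integer $n\ge0$ is {\it admissible} if, for every power
$N$ of~2, the remainder of $n$ modulo $N$ is at most $3N/4$.
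Equivalently, each block $11$ in the binary expansion of $n$ is followed
only by zeros. The positive admissible integers are
\[
1,\,2,\,3,\,4,\,5,\,6,\ 8,\,9,\,10,\,11,\,12,\
16,\,17,\,18,\,19,\,20,\,21,\,22,\ 24,\ 32,\,\dots
\]

\begin{maintheorem}\label{thm:main}
1) The level and the sublevel of a quaternion division algebra are
admissible whenever they are finite.

\vspace{3pt}
\noindent 2)
Every admissible $n\ge1$ is the level of a quaternion division algebra,
and is the sublevel of one. If $n\ge4$, there is such an algebra $D$ with
\[ s(D)=\us(D)=n \]
over the function field of a real variety of dimension $4n-4$.

\vspace{3pt}
\noindent 3)
Exactly $\Fib_{k+3}-1$ of the integers $1,\dots,2^k$ are levels of
quaternion division algebras, where $\Fib_j$ is the $j^{th}$ Fibonacci
number. In particular, the set of levels has density zero.
\end{maintheorem}

Part 1 is Theorem \ref{thm:gaps}; its proof is short and algebraic.
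Parts 2 and 3 follow from Theorem \ref{thm:generic}; see
Corollaries \ref{cor:all} and \ref{cor:count}.

For Part 2 we use the idea of Karoubi and Weibel \cite{KW}, which builds
on \cite{Atiyah,Kahn,KSW}. They replace Azumaya algebras and quadratic
forms on a real variety by Real bundles on its space of complex points,
link the two by Clifford algebras, and detect them with
Stiefel--Whitney classes in Borel cohomology. We apply this to the
generic quaternion algebra in which $-1$ is a sum of $n$ squares.
A shorter sum would produce a correspondence on a quadric, and the
Stiefel--Whitney classes of the trace form show that no such
correspondence exists.

Comparing the two projections of a correspondence is a standard method
in the theory of quadrics, due to Rost, Karpenko, Merkurjev and Vishik;
see \cite{Merkurjev,KM,Vishik}. The new difficulty is that our
correspondence lives on an intersection of four quadrics, whose class
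vanishes in ordinary cohomology modulo~2. Its class in Borel cohomology
does not vanish. Borel cohomology has been applied to the levels of
commutative function fields by Benoist \cite{Benoist}.

\smallskip
Section \ref{sec:gaps} treats the algebraic side, and proves Part 1.
In Section \ref{sec:Real} we construct the generic algebra.
Section \ref{sec:tau} attaches an invariant $\tau$ to group actions
without fixed points, and Section \ref{sec:SW} expresses it as a residue
in the case of our quadric. The level of the generic algebra is computed
in Section \ref{sec:proof}, using an induction on binary digits which
we have placed in the Appendix.

\smallskip
{\it Notation:}
We write $\Gamma$ for the group $\{\pm1\}^3$ of diagonal matrices in
$O_3$, and $\HG^*(Y)$ for the Borel cohomology of a $\Gamma$-space $Y$.
All cohomology has coefficients $\F_2$. Thus
\[ R=\HG^*(\mathrm{pt})=\F_2[x_1,x_2,x_3], \]
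and the linear forms in $R$ are the characters of $\Gamma$.
The determinant character is $\omega=x_1+x_2+x_3$.
The letters $M$ and $N$ always denote powers of~2.

\section{Sums of squares of quaternions}\label{sec:gaps}

In this section, $D$ is a quaternion division algebra over a field $F$.
Since $s(D)=\us(D)=1$ in characteristic~2, we assume that $1/2\in F$.
We refer to \cite{Lam} for quadratic forms.

For $q=(q_1,\dots,q_m)$ in $D^m=F^m\oo D$, set $S(q)=\sum q_j^2$.
If $e_1,\dots,e_4$ is a basis of $D$ and $q=\sum u_k\oo e_k$, then
\begin{equation}\label{eq:Gram}
S(q)=\sum\nolimits_{k,l}\,(u_k\cdot u_l)\,e_ke_l,
\end{equation}
where $u\cdot u'$ is the dot product on $F^m$. So $S(q)$ only depends
on the Gram matrix of the four vectors $u_k$.

It is clear that $\us(D)\le s(D)$. The next lemma, which says that
$s(D)\le\us(D)+1$, is due to Hoffmann \cite{Hoffmann10}.

\begin{lemma}\label{lem:Hoffmann}
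If $S$ has a nontrivial zero on $D^m$, then $s(D)\le m$.
\end{lemma}

\begin{proof}
Write the zero as $q_j=a_j+v_j$, with $a_j\in F$ and $v_j$ in the space
$D_0$ of pure quaternions. The pure part of $S(q)$ is $2\sum a_jv_j$, so
$q$ lies in $W=Fa\oplus(a^\perp\oo D_0)$. If $a\ne0$ and $a\cdot a=0$,
then $s(F)<m$. Otherwise $S$ restricts to a nondegenerate $F$-valued
quadratic form on $W$. This form is isotropic, so it represents $-1$.
\end{proof}

We also need the following fact from the theory of compositions of
quadratic forms; compare \cite{Shapiro}.

\begin{lemma}\label{lem:compose}
Suppose that the form $x\cdot x$ on $F^N$ is anisotropic. Given
$u_1,\dots,u_4$ in $F^N$, there are linear maps $A_k:F^N\to F^N$ such that
\[ A_kx\cdot A_lx=(u_k\cdot u_l)(x\cdot x)
   \qquad\text{for all $k$, $l$ and $x$.} \]
\end{lemma}

\begin{proof}
Let $\pi$ be the Pfister form $x\cdot x$, and $\beta$ its restriction
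to the span $W$ of the $u_k$; we may assume that $W\ne0$.
By polarization, it suffices to find a bilinear map
$W\times F^N\to F^N$ with $\pi(u\ast x)=\beta(u)\pi(x)$.
Every nonzero value of $\beta$ is a similarity factor of $\pi$, so we
may rescale and assume that $\beta$ is a subform
$\beta_t=\langle1,a_1,\dots,a_t\rangle$ of $\pi$, with $t\le3$.

We claim that $\pi\cong\nu\oo\psi$ for Pfister forms $\nu$ and $\psi$,
where $\nu$ contains $\beta_t$ and $\dim\nu\le2^t$.
This is clear for $t=0$. Suppose that it holds for $\beta_{t-1}$, and
write $\nu\cong\beta_{t-1}\perp\eta$ and
$\psi\cong\langle1\rangle\perp\psi'$. By Witt cancellation,
$a_t=b+b'$, where $b$ and $b'$ are values (possibly zero) of $\eta$ and
$\nu\oo\psi'$. If $b'=0$ then $\nu$ contains $\beta_t$. If not, then
$\nu\oo\langle1,b'\rangle$ contains $\beta_t$, and $\pi$ is its product
with a Pfister form by \cite[X.1.10]{Lam}. This proves the claim.

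Since $\dim\nu\le8$, $\nu$ is the norm form of a composition algebra.
Left multiplication on the first factor of $\nu\oo\psi$ is the
required bilinear map.
\end{proof}

\begin{proposition}\label{prop:linear}
Suppose that $x\cdot x$ is anisotropic on $F^N$, and that $N$ divides
$m$. If $S$ has a nontrivial zero on $D^m$, then $S$ vanishes on an
$N$-dimensional $F$-subspace of $D^m$.
\end{proposition}

\begin{proof}
Cut the zero $q$ into blocks of length $N$. Given $x\in F^N$, replace
each block $\sum u_k\oo e_k$ by $\sum A_kx\oo e_k$, using the maps which
Lemma \ref{lem:compose} provides for that block. The result $q(x)$ is
linear in $x$, and $S(q(x))=(x\cdot x)S(q)=0$ by \eqref{eq:Gram}.
Some $u_k$ is nonzero, and the corresponding $A_k$ is injective by
anisotropy. Hence $x\mapsto q(x)$ is injective.
\end{proof}

\begin{theorem}\label{thm:gaps}
If $s(D)$ and $\us(D)$ are finite, they are admissible.
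\end{theorem}

\begin{proof}
Let $n$ be either of these numbers, and suppose that its remainder modulo
$N$ exceeds $3N/4$. Then $N\ge8$, and there is a multiple $m$ of $N$ with
$1\le m-n\le N/4-1$. Now $s(F)\ge n>N/2$, so $s(F)\ge N$ by Pfister's
theorem; that is, $x\cdot x$ is anisotropic on $F^N$.
As $\us(D)<m$, Proposition \ref{prop:linear} yields an $N$-dimensional
space of zeros of $S$ in $D^m$. The conditions
\[ q_n\in F,\qquad q_{n+1}=\dots=q_m=0 \]
amount to $3+4(m-n)<N$ linear equations, so some nontrivial zero
satisfies them. If $q_n\ne0$, dividing by $q_n^2$ shows that $s(D)<n$.
If $q_n=0$, Lemma \ref{lem:Hoffmann} shows the same thing.
This contradicts $n\le s(D)$.
\end{proof}

\begin{example}
No quaternion division algebra has level 7, 13, 14 or 15.
For level~7 the proof only uses the octonions $\mathbb{O}$ over $F$:
a relation $\sum_1^8q_j^2=0$ is an element of $\mathbb{O}\oo D$, and
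multiplying it by a suitable octonion makes $q_8$ zero and $q_7$ central.
\end{example}

\section{A Real Azumaya algebra}\label{sec:Real}

In this section we construct the generic quaternion algebra of level at
most $n$. From here until the Appendix, $n$ is at least~4 unless we
say otherwise.

Let $C$ be the real Clifford algebra of Euclidean $\R^3$, with
anticommuting generators $\sigma_1,\sigma_2,\sigma_3$ of square~1.
Its center is $\C$, with $i=\sigma_1\sigma_2\sigma_3$, and
$C\cong M_2(\C)$ has the complex basis $1,\sigma_1,\sigma_2,\sigma_3$.
The group $\Gamma$ acts on $\R^3$, and hence on the ring $C$. The kernel
$\Gamma_0$ of the determinant acts $\C$-linearly, and the other elements
act antilinearly. Consider the real representation
\[
E=\R\oplus(\R\oplus\R^3)^n, \qquad\text{so that}\quad
E\oo_\R\C=\C\oplus C^n.
\]
The complex projective space $\bP^{4n}$ of $E\oo\C$ is a $\Gamma$-space.
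We write its points as $[z:q_1:\dots:q_n]$, with
$q_j=a_j+\sum_kb_{jk}\sigma_k$. Then
\begin{equation}\label{eq:expand}
z^2+\sum_j q_j^2=\Bigl(z^2+\sum_j a_j^2+\sum_{j,k} b_{jk}^2\Bigr)
   +2\sum_k\Bigl(\sum_ja_jb_{jk}\Bigr)\sigma_k.
\end{equation}

\begin{defn}
Let $Q\subset\bP^{4n}$ be the smooth quadric on which the scalar part of
\eqref{eq:expand} vanishes, and let $V\subset Q$ be the subscheme on
which all of \eqref{eq:expand} vanishes. Both are stable under $\Gamma$.
\end{defn}

\begin{lemma}\label{lem:V}
$V$ is irreducible and generically reduced, of dimension $4n-4$.
None of the coordinates $z$, $b_{jk}$ vanishes identically on $V$.
\end{lemma}

\begin{proof}
Every component of $V$ has dimension at least $4n-4$, while the locus
$a=0$ in $Q$ has dimension $3n-1<4n-4$. So we may discard this locus.
The cone over the rest of $V$ is a hypersurface in the vector bundle on
$\C^n-\{0\}$ whose fiber over $a$ is $\C\oplus(a^\perp)^3$. In each fiber
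it is the affine quadric $z^2+\sum b_{jk}^2=-a\cdot a$, whose quadratic
part has rank at least $3n-5\ge3$. These quadrics are reduced and
irreducible, and lie in no hyperplane of the fiber. The lemma follows.
\end{proof}

The group $\Gamma$ acts on the function field $L=\C(V)$ by
$(\gamma f)(v)=\gamma(f(\gamma^{-1}v))$. This action is faithful,
because $\Gamma$ acts on $b_{1k}/z$ through the character $x_k$.
By Galois descent,
\[ D_n=(C\oo_\C L)^\Gamma \]
is a quaternion algebra over $L^\Gamma$, which is the function field of
a real variety of dimension $4n-4$. The elements of $D_n$ are the
equivariant rational maps from $V$ to $C$. In particular the $q_j/z$
belong to $D_n$, and the sum of their squares is $-1$. Thus $s(D_n)\le n$.

\begin{theorem}\label{thm:generic}
If $n\ge4$ is admissible, then $D_n$ is a division algebra and
$s(D_n)=\us(D_n)=n$.
\end{theorem}

We will prove this in Section \ref{sec:proof}, once the topological
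tools are in place.

\begin{subremark}
Set $G=\Gamma/\Gamma_0$, and let $V^\circ\subset V$ be the open set on
which $\Gamma_0$ acts freely. In the language of \cite[\S2]{KW},
$(V^\circ\times C)/\Gamma_0$ is a Real Azumaya algebra on the $G$-space
$V^\circ/\Gamma_0$, with generic fiber $D_n$. Under the isomorphism
$GR\cong KO_G$ of \cite[Thm.\,2.2]{KSW}, its trace form corresponds to
the bundle associated to $\R\oplus\R^3$. To keep track of the points
outside $V^\circ$, we replace each $\Gamma$-space $Y$ by the $G$-space
$(Y\times E\Gamma)/\Gamma_0$, whose Borel cohomology is $\HG^*(Y)$.
\end{subremark}

\medskip\begin{center}{\it The class of $V$}\end{center}\medskip

A proper equivariant map $\pi:Y\to Y'$ of $\Gamma$-manifolds has a Gysin
map $\pi_*:\HG^*(Y)\to\HG^*(Y')$, which raises degrees by
$\dim_\R Y'-\dim_\R Y$. Gysin maps are functorial, satisfy the projection
formula, are invariant under proper homotopies, and commute with
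restriction to open subsets of $Y'$. We set
\[ \mu_k=x_k(x_k+\omega),\qquad \eps=\mu_1\mu_2\mu_3\in R. \]

\begin{proposition}\label{prop:class}
Let $X$ be a smooth connected projective complex variety of dimension
$4n-4$ on which $\Gamma$ acts smoothly, and let $\pi:X\to Q$ be an
equivariant morphism.
\begin{enumerate}
\item If $\dim\pi(X)<4n-4$, then $\pi_*(1)=0$ in $\HG^6(Q)$.
\item If $\pi$ maps $X$ birationally onto $V$, then $\pi_*(1)=\eps$.
\end{enumerate}
\end{proposition}

\begin{proof}
The class $\pi_*(1)$ comes from cohomology with supports in $Z=\pi(X)$.
If $Z$ has complex codimension $c$ in $Q$, then $H^j_Z(Q)$ is zero for
$j<2c$ and is $\F_2$ for $j=2c$. By the Serre spectral sequence, the
same is true of Borel cohomology with supports. This proves (1).

In case (2), $\pi_*(1)$ comes from the generator in degree $2c=6$.
By \eqref{eq:expand}, $V$ is the zero scheme of an equivariant section of
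$\cO_Q(2)\oo_\R\R^3$, which is generically transverse by
Lemma \ref{lem:V}. Hence $\pi_*(1)$ is the top Stiefel--Whitney class
of this bundle. Now the $\R$-linear bundle underlying a Real line bundle
has $w_1=\omega$, and its $w_2$ is the reduction of the equivariant Chern
class $c_1$; see \cite{Kahn} and \cite[\S5]{KW}. Since
$c_1(\cO(2))=2c_1(\cO(1))$, we have $w_2(\cO(2))=0$. Tensoring $\cO(2)$
with the character $x_k$ therefore gives a plane bundle with
$w_2=x_k^2+\omega x_k=\mu_k$. The Whitney formula yields (2).
\end{proof}

\section{Actions without fixed points}\label{sec:tau}

If $Y$ is a closed $\Gamma$-manifold, we write $\int_Y:\HG^*(Y)\to R$ for
the Gysin map to a point. It is zero when $Y^\Gamma$ is empty. In this
section we describe the secondary invariant which replaces it. This is a
variant of a classical construction in transformation groups (see
\cite{CF,tomDieck}), and it plays the role of the invariant in Rost's
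degree formula \cite{Merkurjev}.

Let $U$ be the sum of the seven nontrivial real characters of $\Gamma$.
Its Euler class is the product $\Delta=\omega\eps$ of the nonzero linear
forms in $R$. By the Gysin sequence, the unit sphere $S(U^k)$ has Borel
cohomology $R/(\Delta^k)$. If $Y^\Gamma=\emptyset$, there is an
equivariant map $\phi:Y\to S(U^k)$ for some $k$: embed $Y$ in a
representation, and project away from the trivial summand.

\begin{defn}
For a closed $\Gamma$-manifold $Y$ with $Y^\Gamma=\emptyset$, define the
$R$-linear map
\[
\tau_Y:\HG^*(Y)\to R[1/\Delta]/R,\qquad \tau_Y(\xi)=\phi_*(\xi)/\Delta^k.
\]
\end{defn}

\begin{lemma}\label{lem:tau}
$\tau_Y$ is independent of $k$ and $\phi$. If $\pi:Y\to Y'$ is an
equivariant map between such manifolds, then
$\tau_Y=\tau_{Y'}\circ\pi_*$.
\end{lemma}

\begin{proof}
The Gysin map of $S(U^k)\subset S(U^k\oplus U^l)$ is multiplication by
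$\Delta^l$. Any two equivariant maps, to $S(U^k)$ and to $S(U^l)$, become
equivariantly homotopic in the join $S(U^k\oplus U^l)$. This proves the
first assertion. For the second, choose $\phi$ to factor through $\pi$.
\end{proof}

\begin{lemma}\label{lem:cover}
Let $\cL$ be an equivariant $\R$-linear line bundle on a closed
$\Gamma$-manifold $Z$, whose sphere bundle $Y$ has no fixed points. Then
$e=w_1(\cL)$ is invertible in $\HG^*(Z)[1/\Delta]$, and for$\xi\in\HG^*(Z)$ we have
\[ \tau_Y(\xi|_Y)\equiv\int_Z\xi/e \pmod R. \]
\end{lemma}

\begin{proof}
The existence of $\phi$ shows that $\Delta^k$ annihilates $\HG^*(Y)$, so
$e$ becomes invertible by the Gysin sequence. Extend $\phi$ radially to
a proper map $\psi:\cL\to U^k$. Its Gysin map is an $R$-linear map
$\psi_*:\HG^*(Z)\to R$. Restricting to $U^k-\{0\}$ shows that
$\psi_*(\xi)\equiv\phi_*(\xi|_Y)$ mod $\Delta^k$.
The composition of $\psi$ with the zero section is the constant map to
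$0\in U^k$, so $\psi_*(e\xi)=\Delta^k\int_Z\xi$ for all $\xi$.
Now invert $\Delta$.
\end{proof}

\section{Stiefel--Whitney classes}\label{sec:SW}

Our goal in this section is a formula for $\tau=\tau_Q$.
The characters occurring in $E$ form the set $\Lambda=\{0,x_1,x_2,x_3\}$.
Thus the equivariant Stiefel--Whitney classes of $E$ are the coefficients of
\[
w(t)=t\,p(t)^n,\qquad\text{where}\quad
p(t)=\prod_{\lambda\in\Lambda}(t+\lambda)=t^4+\omega t^3+e_2t^2+e_3t
\]
and $e_3=x_1x_2x_3$. Note that $\lambda+\lambda'\ne\omega$ for all
$\lambda,\lambda'\in\Lambda$.

Let $\Gr$ be the Grassmannian of real planes in $E$, with tautological
bundle $\cT$. A point $[u+iv]$ lies on $Q$ exactly when $u$ and $v$ are
orthogonal and have the same length. So $Q$ is the space of oriented
planes in $E$, and antilinear elements of $\Gamma$ act with an extra
reversal of orientation. In other words, $Q$ is the sphere bundle of a line
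bundle $\cL$ on $\Gr$ with $w_1(\cL)=w_1(\cT)+\omega$.
A $\Gamma$-stable plane has determinant $\lambda+\lambda'\ne\omega$, so
$Q^\Gamma=\emptyset$.

\begin{lemma}\label{lem:h}
Let $h\in\HG^2(Q)$ be the pullback of $w_2(\cT)$. The map
$R[h]\to\HG^*(Q)$ is onto in degrees less than $4n$.
\end{lemma}

\begin{proof}
The pullback of $\cT$ to $Q$ is the plane bundle underlying $\cO(-1)$.
Since $Q$ has complex dimension $4n-1$, the Lefschetz hyperplane theorem
shows that the powers of $h$ span $H^*(Q)$ in degrees below $4n-1$; also,
$H^{4n-1}(Q)=0$. Now use the Serre spectral sequence.
\end{proof}

We regard $R[h]$ as a subring of $R[t]$ by setting $h=t(t+\omega)$, and
we write $\bar f(t)$ for $f(t+\omega)$. With $\mu_0=0$ we have
$w\bar w=h\Psi^n$, where
\begin{equation}\label{eq:Psi}
\Psi=p\bar p=\prod_{i=0}^3(h+\mu_i)=h^4+\delta h^2+\eps h
\end{equation}
for some $\delta\in R$. There is no cubic term because
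$\mu_1+\mu_2+\mu_3=0$. Differentiating with respect to $t$ gives
\begin{equation}\label{eq:Bezout}
p'\bar p+p\bar p'=\Delta.
\end{equation}
For $\Phi\in R[h]$, we define an element of $R[1/\Delta]$ by
\[
T(\Phi)=\omega\sum_{\lambda\in\Lambda}\Res_{t=\lambda}
   \frac{t\,\Phi\,dt}{h\Psi^n}.
\]

\begin{proposition}\label{prop:residue}
We have $\tau(\Phi)\equiv T(\Phi)$ mod $R$. If $\Phi$ is homogeneous of
degree less than $8n-1$ and $\tau(\Phi)=0$, then $T(\Phi)=0$.
\end{proposition}

\begin{proof}
The real projective space $P$ of $E$ has $\HG^*(P)=R[t]/(w(t))$. The
integral $\int_P f$ is the coefficient of $t^{4n}$ in the remainder of
$f$ modulo $w$, which is the sum over $\Lambda$ of the residues of
$f\,dt/w$. The pairs of orthogonal lines form a hypersurface in
$P\times P$ of class $t+u$, where $t$ and $u$ come from the two factors.
This hypersurface is the projective bundle of $\cT$ over $\Gr$. On it,
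$w_1(\cT)=t+u$ and $w_2(\cT)=tu$, and the pushforward of $t$ to $\Gr$ is~1.
By Lemma \ref{lem:cover},
\[
\tau(\Phi)\equiv\int_{P\times P}\frac{t(t+u)\,\Phi(tu)}{t+u+\omega}
\equiv\int_{P\times P}\frac{\omega t\,\Phi(t(t+\omega))}{t+u+\omega}
\pmod R,
\]
because the two numerators are congruent modulo the denominator.

Since $w(u)=0$, the class $\bar w(t)/(t+u+\omega)$ is represented by a
monic polynomial of degree $4n$ in $u$. Hence the integral of
$1/(t+u+\omega)$ over the second factor is $1/\bar w(t)$. Integrating
over the first factor now gives $T(\Phi)$.

Finally, $T$ lowers degrees by $8n-1$, and $R$ is zero in negative degrees.
\end{proof}

For $r\ge0$, let $\rho_r(\Phi)$ be the coefficient of $h^{4r}$ in the
remainder of $\Phi$ modulo $h\Psi^r$. Equivalently,
\[ \rho_r(\Phi)=\Res_{h=\infty}\frac{\Phi\,dh}{h\Psi^r}. \]
This is an $R$-linear map $R[h]\to R$ which lowers degrees by $8r$.
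The next result allows us to remove the leading binary digit of $n$.

\begin{proposition}\label{prop:digit}
Write $n=N+r$ with $0\le r<N$, and set $\theta=e_3(e_3+\omega^3)$.
There is a map $\kappa:R[h]\to R$, vanishing on polynomials of degree
less than $4r+N$ in $h$, such that
\[
\Delta^{2N}T(\Phi)/\omega=\theta^N\rho_r(\Phi)
   +\omega^{2N}\rho_r(h^{2N}\Phi)+\Delta^N\kappa(\Phi).
\]
\end{proposition}

\begin{proof}
The poles of $t\Phi\,dt/h\Psi^n$ have order at most $n+1\le2N$.
By \eqref{eq:Bezout}, the polynomial $(p'\bar p/\Delta)^{2N}$ is congruent
to 1 modulo $p^{2N}$ and to 0 modulo $\bar p^{\,2N}$. The residue theorem
therefore gives
\[
\Delta^{2N}T(\Phi)/\omega=\Res_{t=\infty}\frac{t\,\Phi\,dt}{h\Psi^r}
   \Bigl(\frac{p'^2\,\bar p}{p}\Bigr)^N.
\]
Using \eqref{eq:Bezout} again, and $p'=\omega t^2+e_3$, we find that
\[
p'^2\,\bar p/p=p'\bar p'+\Delta p'/p=\theta+\omega^2h^2+\Delta p'/p.
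\]
Raise this to the $N^{th}$ power. For any rational function $g$ we have
$\Res_{t=\infty}g(h)\,t\,dt=\Res_{h=\infty}g(h)\,dh$, as one checks on
powers of $h$. This yields the formula, with
\[
\kappa(\Phi)=\Res_{t=\infty}\frac{t\,\Phi\,dt}{h\Psi^r}\,(p'/p)^N.
\]
The denominators are monic in $t$, so $\kappa(\Phi)\in R$. As
$p'/p=O(t^{-2})$, the integrand is $O(t^{-3})\,dt$ when $\Phi$ has degree
less than $4r+N$ in $h$.
\end{proof}

\begin{corollary}\label{cor:vanish}
Let $\Phi\in R[h]$ be homogeneous of degree $2d<8n-1$, with
$\tau(\Phi)=0$. Then $\rho_r(\Phi)$ is divisible by $\omega$.
If moreover $d<4r+N$, then $\rho_r(h^{2N}\Phi)=0$.
\end{corollary}

\begin{proof}
By Proposition \ref{prop:residue}, $T(\Phi)=0$. Since $\omega$ divides
$\Delta$ but not $\theta$, the first assertion follows from
Proposition \ref{prop:digit}. If $d<4r+N$, then $\kappa(\Phi)=0$ and
\[ \theta^N\rho_r(\Phi)=\omega^{2N}\rho_r(h^{2N}\Phi). \]
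So $\rho_r(\Phi)$ is divisible by $\omega^{2N}$. Its degree is
$2d-8r<2N$, so both sides are zero.
\end{proof}

\begin{example}
When $n=6$ we have $N=4$, $r=2$, $\rho_2(1)=0$ and $\rho_2(h^8)=1$.
Hence $\tau(\eps)=\omega/\eps^7$, which is not zero. In general,
$\tau(\eps)$ is not enough to prove Theorem \ref{thm:generic}, and we
will need the higher powers of $h$.
\end{example}

\section{The level of $D_n$}\label{sec:proof}

We can now put the pieces together. The remaining input is
Theorem \ref{thm:induct}, a statement about polynomials in
characteristic~2 whose proof is independent of the rest of the paper.

\begin{proof}[Proof of Theorem \ref{thm:generic}]
It suffices to show that $f_1^2+\dots+f_n^2=0$ has no nontrivial solution
in $D_n$. Indeed, $D_n$ then has no nonzero element of square zero, so it
is a division algebra, and $n\le\us(D_n)\le s(D_n)\le n$.

A nontrivial solution defines an equivariant rational map
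\[ [0:f_1:\dots:f_n]:\ V\dashrightarrow V\cap\{z=0\}, \]
whose target has dimension $4n-5$ by Lemma \ref{lem:V}. The element
$-1\in\Gamma$ defines a real structure on the closure of the graph, and
$\Gamma_0$ acts by automorphisms defined over $\R$. By functorial resolution
of singularities \cite[Ch.\,3]{Kollar}, we get a smooth projective
variety $X$ with $\Gamma$-action and two equivariant morphisms
$\pi_1,\pi_2:X\to Q$. Here $\pi_1$ is birational onto $V$, while the image
of $\pi_2$ has smaller dimension. Note that $X^\Gamma=\emptyset$.

Write $n=N+r$ with $0\le r<N$. Then $N\ge4$, and $r\le N/2$ because $n$ is
admissible. Hence $8r+6<4n$. By Lemma \ref{lem:h}, for $0\le j\le4r$ we
may choose homogeneous elements $A(h^j)$ and $A'(h^j)$ of $R[h]$, of
degree $2j+6$, which represent
\[ \pi_{1*}\pi_2^*(h^j)\qquad\text{and}\qquad\pi_{2*}\pi_1^*(h^j). \]
Their degree in $h$ is at most $j+3$. By Proposition \ref{prop:class}, we
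may take $A(1)=\eps$ and $A'(1)=0$.

Let $f=h^j$ and $g=h^l$ with $j,l\le4r$. By Lemma \ref{lem:tau} and the
projection formula,
\[ \tau\bigl(A(f)\,g\bigr)=\tau_X(\pi_2^*f\cdot\pi_1^*g)
   =\tau\bigl(f\,A'(g)\bigr). \]
So $\tau$ vanishes on $\Phi=A(f)g+fA'(g)$, which is homogeneous of degree
$2(j+l+3)\le16r+6<8n-1$. By Corollary \ref{cor:vanish},
$\rho_r(\Phi)\equiv0$ mod $\omega$, and $\rho_r(h^{2N}\Phi)=0$ if
$j+l+3<4r+N$.

Let $K$ be the fraction field of $R/(\omega)$. In $K$ we have
$\mu_k=x_k^2$, so $\mu_1$ and $\mu_2$ are algebraically independent and
$\eps\ne0$. Extending $K$-linearly, $(A/\eps,A'/\eps)$ is an $n$-pair in
the sense of Definition \ref{def:pair}. This contradicts
Theorem \ref{thm:induct}.
\end{proof}

\begin{corollary}\label{cor:all}
For an integer $n\ge1$, the following are equivalent:
\begin{enumerate}
\item $n$ is the level of a quaternion division algebra;
\item $n$ is the sublevel of a quaternion division algebra;
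\item $n$ is admissible.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorems \ref{thm:gaps} and \ref{thm:generic}, it only remains to
realize $n=1,2,3$. These cases are known; see \cite{Lewis87,Lewis89} and
\cite{KrW}.
\end{proof}

\begin{corollary}\label{cor:count}
The number of levels $n\le2^k$ of quaternion division algebras is
$\Fib_{k+3}-1$, where $\Fib_1=\Fib_2=1$.
\end{corollary}

\begin{proof}
Since $0$ and $2^k$ are admissible, this is the number $a_k$ of admissible
strings of $k$ binary digits. For $k\ge2$, such a string is $0$ or $10$
followed by an admissible string, or else it is $110\cdots0$. Hence
$a_k=a_{k-1}+a_{k-2}+1$, with $a_0=1$ and $a_1=2$.
\end{proof}

\appendix
\section{An induction on binary digits}

This Appendix contains the computation used in Section \ref{sec:proof}.
Let $K$ be a field of characteristic~2, and $\mu_1,\mu_2\in K$ elements
which are algebraically independent over $\F_2$. Set $\mu_0=0$ and
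$\mu_3=\mu_1+\mu_2$, and define $\Psi$, $\delta$ and $\eps$ by
\eqref{eq:Psi}. From now on, `degree' means degree in $h$.

The residue $\rho_r$ makes sense on $K[h]$, and $(f,g)\mapsto\rho_r(fg)$ is
a nondegenerate form on the algebra $B=K[h]/(h\Psi^r)$. There is an
orthogonal decomposition
\[
B=\prod_{i=0}^3B_i,\qquad B_i=K[h]/(h+\mu_i)^{m_i},
\]
where $m_0=r+1$ and $m_1=m_2=m_3=r$. On $B_i$, the functional $\rho_r$ is
the residue at $\mu_i$. If $L>r$ is a power of~2, then $h^L$ equals the
scalar $\mu_i^L$ on $B_i$. These four scalars are distinct, so $1$, $h^L$,
$h^{2L}$ and $h^{3L}$ span the space of elements which are scalar on each
$B_i$.

\begin{defn}\label{def:pair}
Let $n=N+r$ with $0\le r<N$. Consider $K$-linear maps $A$ and $A'$, from
the polynomials of degree at most $4r$ to $K[h]$, which raise degrees by
at most~3 and satisfy $A(1)=1$ and $A'(1)=0$. Set
\[ \langle f,g\rangle=A(f)\,g+f\,A'(g). \]
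We call $(A,A')$ an {\it $n$-pair} if, for all $f,g$ of degree at most $4r$:
\begin{enumerate}
\item[(a)] $\rho_r\langle f,g\rangle=0$;
\item[(b)] $\rho_r(h^{2N}\langle f,g\rangle)=0$ whenever
   $\deg f+\deg g+3<4r+N$.
\end{enumerate}
\end{defn}

\begin{theorem}\label{thm:induct}
If $n\ge1$ is admissible, there is no $n$-pair.
\end{theorem}

Given an $n$-pair, we identify $B$ with the polynomials of degree at most
$4r$, and view $A$ and $A'$ as endomorphisms of $B$ by reducing their
values modulo $h\Psi^r$. Condition (a) says that they are adjoint.
We write $c$ for $h^{2N}\in B$, and define a bilinear form on $B$ by
\[
\beta(f,g)=\rho_r(c\,\langle f,g\rangle)=\rho_r\bigl((cA+Ac)(f)\cdot g\bigr).
\]
We will use twice that $\Res\,(g^2\,dh/h)=(\Res\,g\,dh/h)^2$ at every point.
This is the standard compatibility of residues with the Cartier operator,
which fixes $dh/h$.

\begin{lemma}\label{lem:two}
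If $r=0$ or $r$ is a power of~2, there is no $n$-pair.
\end{lemma}

\begin{proof}
Take $f=g=1$, so that $\langle f,g\rangle=1$. If $r=0$, this contradicts
(a). If $r=M$, then (b) gives $\rho_M(c)=0$. But for $i\ne0$ the residue of
$dh/h\Psi$ at $\mu_i$ is $1/\eps\mu_i$, so
\[
\rho_M(c)=\sum_{i=1}^3\mu_i^{2N}(\eps\mu_i)^{-M}
 =\eps^{-M}\bigl(\mu_1^j+\mu_2^j+(\mu_1+\mu_2)^j\bigr)^M,
\]
where $j=2N/M-1$. This is not zero, because $j$ is odd and $j\ge3$.
\end{proof}

\begin{lemma}\label{lem:three}
If $r=M+M/2$, with $M\ge2$ and $N\ge4M$, there is no $n$-pair.
\end{lemma}

\begin{proof}
Since $N>3$, (b) shows that $\beta(1,g)=\beta(g,1)=0$ for all $g\in B$.
Hence $A(c)=c$ and $A'(c)=0$ in $B$. Now (a) gives
$\rho_r(1)=\rho_r(c)=\rho_r(c^2)=0$.

By repeated squaring, $h^{2N/M}$ is congruent modulo $\Psi^2$ to a linear
combination of $h$, $h^2$ and $h^4$. As $h\Psi^r$ divides $\Psi^{2M}$, it
follows that $c\in B$ has degree at most $4M$. Since $8M+3<4r+N$,
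(b) applies to $f=g=c$, and gives $\rho_r(c^3)=0$.

Therefore $\rho_r$ vanishes on the identity element of $B_1$. Its value
there is the $(M/2)^{th}$ power of the residue of $dh/h\Psi^3$ at $\mu_1$.
With $s=h+\mu_1$ we have $\Psi=\eps s+\delta s^2+s^4$, and
$\delta/\eps=\mu_1^{-1}+\mu_2^{-1}+\mu_3^{-1}$. So this residue is
\[
\eps^{-3}\bigl(\mu_1^{-3}+\mu_1^{-2}\delta/\eps\bigr)
 =\eps^{-3}\mu_1^{-2}(\mu_2^{-1}+\mu_3^{-1})=\eps^{-4}\ne0,
\]
which is a contradiction.
\end{proof}

\begin{lemma}\label{lem:commute}
Suppose that $r=M+r'$, with $0<r'<M/2$ and $N\ge4M$. Then $\beta=0$ for
every $n$-pair.
\end{lemma}

\begin{proof}
Suppose not. There is a nonzero polynomial $Y(h,\tilde h)$, of degree at
most $4r$ in each variable, such that
\[ \beta(f,g)=(\rho_r\oo\rho_r)\bigl(Y(h,\tilde h)f(h)g(\tilde h)\bigr). \]
If $h^j\tilde h^l$ is a monomial of maximal total degree in $Y$, its
coefficient is $\beta(h^{4r-j},h^{4r-l})$. By (b),
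$8r-j-l+3\ge4r+N$. Hence the total degree of $Y$ is at most $4r'+3$, which
is less than $2M$.

If $f$ and $g$ both lie in $B_i$, then so does $\langle f,g\rangle$, and
$\beta(f,g)=\mu_i^{2N}\rho_r\langle f,g\rangle=0$. Thus $Y$ maps to zero in
\[
B_i\oo B_i=K[s,\tilde s]/(s^{m_i},\tilde s^{\,m_i}),\qquad
s=h+\mu_i,\quad\tilde s=\tilde h+\mu_i.
\]
Set $u=h+\tilde h=s+\tilde s$, and write $Y=u^aY_0$ in such a way that
$y(h)=Y_0(h,h)$ is nonzero; note that $a<2M$. Since $M<m_i\le2M$, we have
$u^{2M}=0$ in $B_i\oo B_i$. Hence in this ring
\[
0=u^{2M-1-a}\,Y=u^{2M-1}y(h)
 =y(h)\sum_{j=0}^{2M-1}s^{2M-1-j}\,\tilde s^{\,j}.
\]
The coefficient of $\tilde s^{\,m_i-1}$ shows that $y$ vanishes to order at
least $2m_i-2M$ at $\mu_i$. Summing over $i$ gives $\deg y\ge8r'+2$.
As $r'\ge1$, this contradicts $\deg y\le4r'+3$.
\end{proof}

\begin{lemma}\label{lem:descend}
Under the hypotheses of Lemma \ref{lem:commute}, every $n$-pair restricts
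to an $r$-pair.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:commute}, $A$ commutes with $c$ on $B$. So it commutes
with every $\eta\in B$ which is scalar on each $B_i$, and
$\rho_r(\eta\langle f,g\rangle)=0$ by adjointness. Since $2M>r$, we may take
$\eta=h^{4M}$ and $\eta=h^{6M}$.

Let $f$ and $g$ have degree at most $4r'$, and set $\Phi=\langle f,g\rangle$.
At infinity we have $h^4/\Psi=1+O(h^{-2})$ and
$h^6/\Psi=h^2+\delta+O(h^{-1})$. Taking $M^{th}$ powers, we get
\begin{align*}
0=\rho_r(h^{4M}\Phi)&=\rho_{r'}(\Phi)
   &&\text{if }\deg\Phi<4r'+2M;\\
0=\rho_r(h^{6M}\Phi)&=\rho_{r'}\bigl((h^{2M}+\delta^M)\Phi\bigr)
   &&\text{if }\deg\Phi<4r'+M.
\end{align*}
The first inequality always holds, as $\deg\Phi\le8r'+3<4r'+2M$.
This proves (a) for $r=M+r'$, and then the second line proves (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:induct}]
We use induction on the number of ones in the binary expansion of
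$n=N+r$. If there are at most two, Lemma \ref{lem:two} applies.
Otherwise $r=M+r'$ with $0<r'<M$. Since $n$ is admissible, so is $r$, and
we have $N\ge4M$ and $r'\le M/2$. If $r'=M/2$, Lemma \ref{lem:three}
applies. If $r'<M/2$, an $n$-pair would yield an $r$-pair by
Lemma \ref{lem:descend}, and there is none by induction.
\end{proof}

\end{document}
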